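# Nonlinear Instability of Vibrating Membranes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a membrane that moves with zero mean curvature in the Minkowski space $\mathbb R^{1,3}$, with its boundary fixed on two concentric circles in a plane. We prove that, for every ratio of the radii, the flat membrane is nonlinearly unstable: there are initial data, arbitrarily small in $C^\infty$, whose evolution becomes singular in finite time. No resonance or genericity condition is imposed on the eigenfrequencies.

## 1. Introduction

A surface moved by its own tension obeys a hyperbolic version of the mean curvature flow. Yau [18, p. 242] raised the problem of the global behaviour in time of such vibrating membranes. He, Kong and Liu [7] studied his model $X_{tt}=H\vec n$ and discussed the stability of the hyperplane. They also observed that the model is the slow motion limit of the equation for timelike extremal hypersurfaces in Minkowski space. For a graph, this last equation is
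$$\partial_t\frac{z_t}{\sqrt{1+|\nabla z|^2-z_t^2}}=\operatorname{div}\frac{\nabla z}{\sqrt{1+|\nabla z|^2-z_t^2}}.\tag{1.1}$$

On the whole space, small localized solutions of (1.1) disperse and are global, by Brendle [2] and Lindblad [10]. A string with fixed ends also stays smooth if its data are small [11]. In contrast, closed strings in $\mathbb R^{1,2}$ and closed axially symmetric membranes become singular [15, 17], but these are far from any equilibrium.

This leaves a basic question. *Does a flat membrane with fixed boundary stay smooth for all time if it is struck gently enough?* Waves cannot escape. On the other hand, the flat membrane minimizes area, and (1.1) is linearly degenerate, so its waves do not steepen into shocks.

The question resembles the instability problem for anti-de Sitter space [1]. Moschidis [14] proved that instability for massless Vlasov matter, in a topology of low regularity. For small smooth solutions of confined quasilinear equations, large growth of Sobolev norms has been proved in [4, 13], and by Kehle and Moschidis [8] for a wave equation on generic Schwarzschild–AdS backgrounds. These results on norm growth do not produce singularities.

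We show that the answer is negative for **every** annular membrane (Theorem 2.1). The singularity is geometric: the motion cannot be continued even as a smooth timelike immersion. Our proof does not cover the full disc.

The idea is to construct a resonance, since none is assumed. The circle method gives high eigenmodes for which a signed sum of the frequencies is extremely close to a multiple of the frequency of a light ray bouncing between the two circles. A very small vibration in these modes locks the ray in phase, and a short pulse carried by the ray is then amplified exponentially. This kind of amplification is known for linear waves in a cavity with a prescribed moving wall [5, 12]. We also use relative energy, in the spirit of [3], and an interaction functional of Glimm's type [6].

Section 2 contains the equations and the main theorem. In Section 3 we select the modes, and in Section 4 we construct the vibration that locks the ray. Section 5 treats the linearized equation, and Section 6 the energy of the perturbation. Section 7 completes the proof.

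## 2. Membranes with fixed boundary

Fix $0<a<1$ and put
$$\mathscr A=\{a\le r\le1\}\subset\mathbb R^2\times\{0\},\qquad L=1-a,\qquad \rho=\pi/L .$$
A *membrane* on $[0,T]$ is a smooth map $X:[0,T]\times\mathscr A\to\mathbb R^3$, equal to the inclusion on $\partial\mathscr A$, such that $(t,X)$ is a timelike immersion with zero mean curvature. It has *data* $(f_0,f_1)$ if for small $t$ it is the graph of a function $z$ with $(z,z_t)|_{t=0}=(f_0,f_1)$.

**Theorem 2.1 (Nonlinear instability).** *For every $a\in(0,1)$ and every integer $s\ge2$ there are a constant $C$ and a sequence of smooth radial data with*
$$\eta=\|f_0\|_{C^s}+\|f_1\|_{C^s}\to0$$
*such that a membrane with these data exists for a short time, but none exists on $[0,\eta^{-C}]$.*

Letting $s\to\infty$ gives such data tending to zero in $C^\infty$.

We first reduce the equations. For radial data, the normal component of the rotation field solves the Jacobi equation with zero initial and boundary values, so it vanishes. Thus every membrane with radial data is rotationally symmetric, and $r>0$ on it because it is immersed.

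Parametrize its profile curve so that it moves normally:
$$(r,z)_\sigma=|(r,z)_\sigma|(\cos\theta,\sin\theta),\qquad (r,z)_t=\sin\psi\,(-\sin\theta,\cos\theta),\qquad|\psi|<\tfrac\pi2 .$$
The ambient coordinates solve the wave equation of the induced metric. For the coordinate $t$, this says that $r|(r,z)_\sigma|/\cos\psi$ is independent of time. We choose $\sigma\in[0,E]$ so that this quantity equals $1$. The other coordinates give
$$(r,z)_{tt}=\partial_\sigma\big(r^2(r,z)_\sigma\big)-r^{-1}\cos^2\psi\,(1,0).\tag{2.1}$$
Hence $\theta_t=r\psi_\sigma$ and $\psi_t=r\theta_\sigma+r^{-1}\cos\psi\sin\theta$. With $\alpha=\theta+\psi$, $\beta=\theta-\psi$ and $D_\pm=\partial_t\pm r\partial_\sigma$, we get
$$D_+(r,z)=(\cos\alpha,\sin\alpha),\qquad D_-(r,z)=-(\cos\beta,\sin\beta),$$
$$D_-\alpha=-D_+\beta=\frac{\sin\alpha+\sin\beta}{2r}.\tag{2.2}$$
At both ends $\alpha=\beta$. Everywhere,
$$|\alpha-\beta|<\pi .\tag{2.3}$$
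We shall contradict (2.3).

The function $1-rr_\sigma=1-\frac12(\cos\alpha+\cos\beta)$ is nonnegative, and its integral is constant in time. So, as the data tend to zero,
$$r^2=a^2+2\sigma+o(1)\quad\text{uniformly in }t.\tag{2.4}$$

For a graph $z(t,r)$ we write (1.1) as
$$\mathcal M(z)=r^{-1}\partial_\mu\big(r\Pi^\mu(\partial z)\big)=0,\qquad \Pi=(z_t,-z_r)/\sqrt{1+z_r^2-z_t^2}.$$

## 3. Resonances

Write the radial Dirichlet eigenfrequencies of $\mathscr A$ as $\omega_k=\rho(k-d_k)$, $k\ge1$. Their squares are the eigenvalues of $-\partial_r^2-1/(4r^2)$. Comparison with the potentials $0$ and $-1/(4(r-a)^2)$ gives $0<d_k<\frac14$. McMahon's expansion [16, §10.21(x)] gives
$$d_k\sim\gamma k^{-1}+\gamma_3k^{-3}+\gamma_5k^{-5}+\cdots,\qquad\gamma=1/(8a\rho^2).\tag{3.1}$$
We put $\omega_{-k}=-\omega_k$ and $d_{-k}=-d_k$.

We use $4B$ modes, grouped in $2B$ *pairs*
$$k_{2i-1}=K_i,\qquad k_{2i}=K_i+n_i .$$
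The $K_i=Kx_i$ are even integers, $K\to\infty$, and $x$ stays in a compact subset of $(0,\infty)^{2B}$. We take $n_i=1$ for odd $i$, $n_2=n+1$, and $n_i=n$ for the other even $i$. The integer $n\ge10$ is fixed after Lemma 4.2, with neither $n$ nor $n+1$ a square. Let $\nu=(\omega_{k_1},\dots,\omega_{k_{4B}})$.

The pairs $2\ell-1$ and $2\ell$ form the $\ell$-th *block*. Let $m^{(\ell)}\in\mathbb Z^{4B}$ have entries $(1,-1,-1,1)$ in this block and zero elsewhere. Put
$$j_\ell=n_{2\ell}-1,\qquad\Delta^{(\ell)}=m^{(\ell)}\cdot\nu-j_\ell\rho .$$
Let $m_*$, $J$, $\Delta_0$ be the sums over $\ell$ of $m^{(\ell)}$, $j_\ell$, $\Delta^{(\ell)}$. With $t_i=1/x_i$,
$$\Delta_0=\rho\gamma K^{-2}\mathcal F(x)+O(K^{-3}),\qquad\mathcal F=\sum(-1)^in_it_i^2 .$$

Let $\mathcal H=\{\mathcal F=0\}$. A *generic* point of $\mathcal H$ is one outside countably many proper algebraic subsets. A *symbol* of order $b$ is a quantity with an expansion $\sum_{h\ge0}K^{b-h}c_h(x)$, with rational $c_h$, valid as $x$ tends to a generic point. An integer combination of eigenfrequencies is *trivial* if all its terms cancel formally. We write $|m|=\sum|m_q|$.

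**Lemma 3.1.** *Let $x$ tend to a generic point of $\mathcal H$, and fix $m\in\mathbb Z^{4B}$.*

(a) *If $m\notin\mathbb Zm_*$, then $\operatorname{dist}(m\cdot\nu,\rho\mathbb Z)\gtrsim K^{-2}$.*

(b) *Let $k-K_i$ be fixed for some $i$. For all $l$, each of $m\cdot\nu\pm\omega_l$ and $m\cdot\nu-\omega_k\pm\omega_l$ is trivial or has modulus $\gtrsim K^{-4}$.*

(c) *If $|m|\in\{0,2\}$ and $k,l\asymp K$, then $m\cdot\nu\pm\omega_k\pm\omega_l$ is trivial or has modulus $\gtrsim K^{-3}$.*

*The reciprocals of the small divisors in* (a) *and* (b) *are symbols.*

**Proof.** In the variables $t_i$, the set $\mathcal H$ is part of an irreducible quadric that is invariant under all sign changes. So if a rational function vanishes on $\mathcal H$, its odd part in each variable does too. For (a) and (b) we show that the first nonzero coefficient of the divisor does not vanish identically on $\mathcal H$.

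(a) Up to a constant, this coefficient is $\sum(m_{2i-1}+m_{2i})t_i$ or, if that is zero, $\sum m_{2i}n_it_i^2$. The latter is a multiple of $\mathcal F$ only if $m\in\mathbb Zm_*$.

(b) Write the combination as $\rho\sum c_k(k-d_k)$. Since $|\sum c_kd_k|<\frac12$, we may assume $\sum c_kk=0$. This determines $l$.

Let $p_i$ be the sum of the coefficients of the indices near $K_i$, leaving out $l$. If $p=0$, then $l$ is bounded and $d_l$ dominates. Otherwise the coefficient of $K^{-1}$ is proportional to $p\cdot t-1/(p\cdot x)$. By sign changes, this vanishes on $\mathcal H$ only if $|p|=1$.

In that case $l$ is also at a fixed distance from some $K_i$. Let $S_{ih}=\sum c_k(k-K_i)^h$, summed over all the indices near $K_i$. Then $S_{i0}=0$ and $\sum_iS_{i1}=0$. If all moments of order below $h$ vanish, the next coefficient is that of $K^{-h-1}$, and it is proportional to $\sum_iS_{ih}t_i^{h+1}$.

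- For $h=1$, this cannot be a nonzero multiple of $\mathcal F$, whose coefficients sum to $J\ne0$.
- For $h=2$, it vanishes on $\mathcal H$ only if every $S_{i2}=0$.
- If all these moments vanish, then by Vandermonde's determinant only a group with four distinct indices can have nonzero coefficients. There is at most one such group, and its moment $S_{i3}$ is nonzero.

(c) Again the signed indices must sum to zero. If three signs agree, the signed sum of the $d$'s is of size $K^{-1}$. Otherwise use $d_{k-1}-2d_k+d_{k+1}\asymp K^{-3}$. ∎

**Lemma 3.2.** *For every integer $R\ge2$ there is $B\ge2$ with the following property. Given $x^0\in\mathcal H$ and $\tau\in\mathbb R$, the $K_i$ can be chosen so that $x\to x^0$ and $K^{2R-1}\Delta_0\to\tau$.*

**Proof.** We may replace $d_k$ by a long truncation of (3.1). Then $K^2\Delta_0=\sum f_i(K_i)$, where $|f_i^{(h)}|\asymp K^{-h}$ for each $h$. Choose the $K_i$ independently and uniformly among the even integers with $|x_i-x_i^0|<\eta$, for a small $\eta>0$. There is $c>0$, depending only on $R$, such that
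$$|\mathbb E\,e^{i\vartheta f_i(K_i)}|\le C|\vartheta|^{-c}\qquad(1\le|\vartheta|\le K^{2R}).$$
For $|\vartheta|\le K^{1/2}$ this is the Kusmin–Landau inequality. For larger $|\vartheta|$, choose $h\ge2$ so that $v=|\vartheta|K^{-h}\in[K^{-3/2},K^{-1/2}]$. Van der Corput's test [9, Chapter 8] bounds the mean by
$$C\big(v^{1/(2^h-2)}+K^{-2^{2-h}}v^{-1/(2^h-2)}\big),$$
which is at most a negative power of $K$.

Take $2Bc>1$, and let $\Phi\in C_c^\infty(\tau-\eta,\tau+\eta)$ have integral $1$. Fourier inversion and dominated convergence show that
$$K^{2R-3}\,\mathbb E\,\Phi(K^{2R-1}\Delta_0)$$
tends to the density at $0$ of $\rho\gamma\mathcal F(x)$, with $x$ uniform in the box. The range $|\vartheta|>K^{2R}$ is negligible by the decay of $\hat\Phi$. The limiting density is positive, so suitable $K_i$ exist for large $K$. Finally let $\eta\to0$ slowly. ∎

## 4. Approximate solutions

We unfold the radial interval to the circle $y\in\mathbb R/2L\mathbb Z$, with $r=a+|y|$ for $|y|\le L$. Functions satisfying the Dirichlet condition are extended oddly, and $\langle\cdot\rangle$ denotes the mean over $y$.

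Normalize the eigenfunctions $\phi_k=\phi_{-k}$ by $\langle r\phi_k^2\rangle=1/(2\omega_k^2)$ and $\phi_k'(a)>0$. Put $g_k=(\partial_y+i\omega_k)\phi_k$, so that $g_{-k}=\bar g_k$. The Bessel asymptotics give, as $k\to+\infty$,
$$g_k=r^{-1/2}e^{ik\rho y}+k^{-1}\big(v_+e^{ik\rho y}+v_-e^{-ik\rho y}\big)+O(k^{-2}),\tag{4.1}$$
with fixed piecewise smooth functions $v_\pm$.

Let $\mathcal K_h=\langle r^{-1}e^{2ih\rho y}\rangle$. Integration by parts and the convexity of $1/r$ give
$$\mathcal K_h>0,\qquad\mathcal K_h=c_ah^{-2}+O(h^{-4}),\qquad c_a=\frac{a^{-2}-1}{4\rho^2L}.\tag{4.2}$$

We construct three formal power series in the variables $A_qe^{\pm i\varphi_q}$, $1\le q\le 4B$. The first solves $\mathcal M(z)=0$, with $\partial_t=\Omega\cdot\partial_\varphi$:
$$z=\sum_q2A_q\phi_{k_q}\cos\varphi_q+z_3+z_5+\cdots,\qquad\Omega=\nu+\mu(A)+\cdots .$$
Here $\mu$ is quadratic in $A$.

Let $\alpha,\beta$ be the angles of this graph. Its light rays move on the circle with speed $c$, where $c=\cos\alpha$ for $y>0$ and $c=\cos\beta$ for $y<0$. Thus
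$$1-c=\tfrac12G^2+O(|\partial z|^4),\qquad G=(\partial_y+\partial_t)z=G_1+G_3+\cdots .$$
Put $\bar D=\partial_t+c\,\partial_y$. The second series, $Y=y+Y_2+Y_4+\cdots$, puts the ray equation in normal form:
$$\chi=m_*\cdot\varphi-J\rho Y,\qquad\bar D\chi=\Delta+V(\chi).\tag{4.3}$$
Here $\Delta=\Delta_0+O(|A|^2)$ is a constant, and $V$ is a cosine series with no constant term.

The third series, $\Theta$, is continuous on the circle and solves
$$\bar D\Theta+\kappa\Theta=\frac1{2r^{3/2}}\begin{cases}-\sin\beta,&y>0,\\ \ \ \sin\alpha,&y<0,\end{cases}\qquad\kappa=\frac{\cos\alpha-\cos\beta}{2r}.\tag{4.4}$$

**Lemma 4.1.** *These series exist, and their scalar coefficients are symbols. The coefficients of degree $h$ are $O(K^{C_0h})$, where $C_0$ is an absolute constant. Each derivative in $t$ or $r$ costs a factor $K$. On each half of the circle they extend, with the same bounds and equations, to $a/2\le r\le2$.*

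**Proof.** We solve degree by degree, for each harmonic $e^{im\cdot\varphi}$.

For $z$ we solve a Bessel equation with frequency $m\cdot\nu$, where $|m|$ is odd. By Lemma 3.1(b), the only obstructions are multiples of $\phi_{k_q}\cos\varphi_q$. They are removed by correcting $\Omega_q$, and we take $z_h$ orthogonal to these functions.

For $Y$ and $\Theta$ we invert $im\cdot\nu+\partial_y$ on the circle, using Lemma 3.1(a). The case $m=hm_*$ occurs only for $Y$, by parity. There we put the coefficient of $e^{ih(m_*\cdot\varphi-J\rho y)}$ into $\Delta+V$, and invert on the other Fourier modes. The symmetry $(\varphi,y)\mapsto(-\varphi,-y)$ makes $V$ even.

Consider finite sums of functions $e^{iK(p\cdot x)\rho y}$, $p\in\mathbb Z^{2B}$, multiplied by symbols that are smooth in $y$ on each half circle. By Hankel's expansion, this class contains a basis of solutions of each homogeneous equation above. It is closed under products and derivatives. It is closed under primitives too, by repeated integration by parts when $p\neq0$. Boundary values are symbols because the $K_i$ are even.

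Variation of constants therefore preserves the class, once we divide by the boundary determinant. That determinant is comparable to a divisor of Lemma 3.1. For $m=hm_*$ we expand the inverse in powers of $\Delta_0$ instead.

Each step loses at most an absolute power of $K$. The nonlinearity is at least cubic, and $1-c$ and $\kappa$ are at least quadratic. Induction thus gives order at most $C_0(h-1)$ for the terms of degree $h$ in $\partial z$, $\Omega$ and $Y$, and order at most $C_0h$ for $\Theta$. ∎

We need the cubic terms explicitly. For signed indices with $l=k+k'+k''$, all of size $K$, put
$$H(k,k',k'')=\tfrac12\sum\langle r\,g_k\bar g_{k'}\bar g_{k''}\bar g_l\rangle=\mathcal K_{k+k'}+\mathcal K_{k+k''}+\mathcal K_{k'+k''}+O(K^{-1}).$$
The sum runs over the six orderings of $k,k',k''$.

The quartic part of the Lagrangian is $\frac18r(z_r^2-z_t^2)^2$. Suppose three distinct modes have total frequency $\nu'=\omega_l+O(K^{-2})$. Testing the equation against $\phi_l$ shows that their product contributes to $z_3$ the multiple
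$$\frac{\omega_l}{\omega_l-\nu'}\,\big(H(k,k',k'')+O(K^{-3})\big)\tag{4.5}$$
of $\phi_l$.

In the same way, the quadratic frequency shift of a mode $l\asymp K$ is
$$\mu_l=-\omega_l\sum_qH(l,k_q,-k_q)A_q^2,\tag{4.6}$$
where a term with $k_q=l$ is halved. The components of $\mu$ are the $\mu_{k_q}$.

Let $C_*$ be the coefficient of $A_1\cdots A_{4B}e^{i(m_*\cdot\varphi-J\rho y)}$ in $(1-c)\partial_yY$. Then
$$V=2J\rho\,C_*A_1\cdots A_{4B}\cos\chi+\text{terms of higher degree}.$$
Let $C^{(\ell)}$ be the corresponding coefficient for the $\ell$-th block alone. To *restrict* a symbol to $\Delta_0=0$, or to $\Delta^{(\ell)}=0$, means to solve that equation for one $x_i$ as a formal series in $1/K$ and substitute.

**Lemma 4.2.** *For a block with modes $K_1,K_1+1,K_2,K_2+n$, the restriction of $C^{(\ell)}$ to $\Delta^{(\ell)}=0$ is $\gamma^{-1}K_1^2\Gamma_n+O(K)$, where*
$$\Gamma_n=-(n+1)\mathcal K_1\mathcal K_n+\frac{\mathcal K_{n-1}}{n-1}\big[n(n-4)\mathcal K_1+(4n-1)\mathcal K_n\big].$$

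**Proof.** Put $j=n-1$. On the restriction, $K_2^2=nK_1^2+O(K)$ and
$$d_{K_1}-d_{K_1+1}=d_{K_2}-d_{K_2+n}=\gamma K_1^{-2}+O(K^{-3}).$$
Up to $O(1)$, we need the resonant coefficient of $\frac12G_1^2\partial_yY_2+G_1G_3$.

Consider the first product. For the pair with gap $h\in\{1,n\}$, the coefficient of $e^{-ih\rho y}$ in the difference harmonic of $\frac12G_1^2$ is $\mathcal K_h+O(K^{-1})$. In $\partial_yY_2$ it is therefore $-h\mathcal K_hK_1^2/\gamma+O(K)$, and the other Fourier modes contribute $O(1)$.

For two modes from different pairs, the small divisor is of size $K^{-1}$ and its numerator is $O(K^{-1})$, by (4.1). These terms of $\partial_yY_2$ are $O(K)$ in $L^2$. So the first product contributes
$$-(n+1)\mathcal K_1\mathcal K_nK_1^2/\gamma+O(K).$$

In the second product, let $G_1$ supply the index $k\in\{K_1,-K_1-1,-K_2,K_2+n\}$. The other three modes force a frequency $\nu'$ with
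$$\omega_l-\nu'=-\rho(d_k+d_l),\qquad l=j-k.$$
The forcing is $O(K)$, so the part of $z_3$ orthogonal to $\phi_l$ contributes $O(K)$. By (4.5), the remaining part contributes
$$-\frac l{d_k+d_l}\,H\,\langle g_kg_le^{ij\rho y}\rangle+O(K).$$

For $k=-K_2$ and $k=K_2+n$, the factor $H\langle\cdots\rangle$ equals $\mathcal K_1\mathcal K_j+O(K^{-1})$. Moreover, its two values differ by only $O(K^{-2})$. Indeed, they are related by a bounded common shift of the indices near $K_2$. When (4.1) is inserted, the rapidly oscillating terms integrate to $O(K^{-2})$, and the other terms change only through the factors $k^{-1}$.

By (3.1), the two prefactors add up to
$$\frac{K_2(K_2+j)^2-(K_2+1)^2(K_2+n)}{\gamma j}+O(K)=\frac{n(n-4)K_1^2}{\gamma j}+O(K).$$
For the other two values of $k$, the common factor is $\mathcal K_n\mathcal K_j+O(K^{-1})$, and the prefactors add up to
$$\frac{(K_1+1)(K_1+n)^2-K_1(K_1-j)^2}{\gamma j}+O(K)=\frac{(4n-1)K_1^2}{\gamma j}+O(K).$$
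Adding the three contributions gives the result. ∎

By (4.2), $\Gamma_n=-2c_a\mathcal K_1n^{-2}+O(n^{-3})$. We fix $n$ so large that $\Gamma_n\Gamma_{n+1}\ne0$.

**Lemma 4.3.** *The restriction of $C_*$ to $\Delta_0=0$ is not the zero series.*

**Proof.** Its coefficients are rational functions on $\mathcal H$. We examine their poles near a generic point of
$$\mathcal H'=\{x_{2\ell}=\sqrt{n_{2\ell}}\,x_{2\ell-1}\text{ for all }\ell\}.$$
There the $K^2\Delta^{(\ell)}$ may be taken as part of a formal coordinate system.

Only harmonics obtained from $m_*$ by deleting entries contribute to $C_*$. We claim that the only divisors that degenerate on $\mathcal H'$ are those of $Y$ for a union $S$ of blocks, namely $\Delta_S=\sum_{\ell\in S}\Delta^{(\ell)}$.

Since $\sqrt{n_{2\ell}}$ is irrational, $p\cdot x$ and $p\cdot t$ vanish on $\mathcal H'$ only for $p=0$, and $(p\cdot x)(p\cdot t)=1$ there only for $|p|=1$. For $Y$, this leaves unions of pairs, and $\sum(-1)^in_it_i^2$ vanishes only for unions of blocks. For $z$, it leaves one mode of a pair $i$ together with a nonempty set $P$ of other pairs. The leading coefficient is then
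$$\sum_{i'\in P}(-1)^{i'}n_{i'}(t_{i'}^2-t_i^2).$$
For this to vanish, each block not containing $i$ must be complete or absent. But then every block that meets $P$ contributes $-j_\ell t_i^2<0$. This proves the claim.

Now $C_*$ is obtained by alternately applying $(1-c)\partial_y$ and inverting $\nu\cdot\partial_\varphi+\partial_y$. Its most singular terms come from chains $S_1\subset\dots\subset S_{B-1}$ that add one block at a time. The first block gives its coefficient $C^{(\ell)}$, and each inversion at $S$ gives $1/(i\Delta_S)$.

Define $m_S$ and $J_S$ by summing over $S$. Adding the block $\ell$ to $S$ multiplies the resonant coefficient by $-i\rho J_SC^{(\ell)}$, when all the $\Delta^{(\ell)}$ vanish. To see this, note that the intermediate equations, starting from $e^{i(m_S\cdot\varphi-J_S\rho y)}$, are solved by $e^{i(m_S\cdot\varphi-J_S\rho Y^{(\ell)})}$, where $Y^{(\ell)}$ is the series of that block alone.

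Hence the part of $C_*$ that is homogeneous of degree $1-B$ in the $\Delta^{(\ell)}$ is
$$(-\rho)^{B-1}\prod_\ell C^{(\ell)}\Big|_{\Delta^{(\ell)}=0}\ \sum_{\text{chains}}\ \prod_{h=1}^{B-1}\frac{J_{S_h}}{\Delta_{S_h}} .$$
The first product is nonzero by Lemma 4.2. Evaluate the sum at $(\Delta^{(\ell)})=(1-B,1,\dots,1)$, which satisfies $\Delta_0=0$. Put $j=n-1$ and $\vartheta=n/j$. Sorting the chains by the position of the first block gives
$$(B-1)!\,j^{B-1}\sum_{h=0}^{B-1}(-1)^h\binom{\vartheta+B-2}h=(B-1)!\,(-j)^{B-1}\binom{\vartheta+B-3}{B-1}.$$
This is nonzero, because $\vartheta$ is not an integer. ∎

We now choose the parameters. Take an integer $R$ that exceeds $s$ by a sufficiently large absolute constant, and take $B$ from Lemma 3.2. Put
$$\varepsilon=K^{-R},\qquad A_q=\varepsilon\sqrt{I_q},\qquad M=48s+26,$$
with $I$ in a compact subset of $(0,\infty)^{4B}$. By Lemma 4.1, all our series become formal series in $1/K$. By (4.6),
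$$\Delta=\Delta_0+\varepsilon^2K\big(\Lambda_{m_*}(I)+o(1)\big),\qquad\Lambda_m(I)=-\rho\sum_ix_i\mathcal K_{n_i}(m_{2i-1}I_{2i}+m_{2i}I_{2i-1}).\tag{4.7}$$
The linear map $m\mapsto\Lambda_m$ is injective.

The restriction of $V$ to $\Delta=0$ is nonzero, since its term of lowest degree in $A$ is nonzero by Lemma 4.3. Let $K^{-e_0}V_0(x,I,\chi)$ be its leading term. Choose a generic $x^0\in\mathcal H$ and a positive $I^0$ with $V_0(x^0,I^0,\cdot)\ne0$. Since $K^2V$ has negative order, Taylor's formula in the eliminated variable gives, as $x\to x^0$,
$$V=K^{-e_0}V_0(x^0,I,\chi)+o\big(K^{-e_0}+|\Delta|\big)\quad\text{in }C^2_\chi .\tag{4.8}$$

Truncate all series at a degree $N$ that is large compared with $e_0M$. By Lemma 3.2, choose the $K_i$ so that
$$x\to x^0,\qquad \Delta_0/(\varepsilon^2K)\to-\Lambda_{m_*}(I^0).$$

One more condition will be needed in Section 5. Call a triple $(m,k,l)$, with $|m|\le N$ even and $k,l\ge1$, *exceptional* if
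$$D_{mkl}=\omega_k+\omega_l-m\cdot\nu$$
is nontrivial and $|D_{mkl}|<K^{-5}$. For such a triple, $k+l=\sum m_qk_q$ and $d_k+d_l=O(1/K)$. So $k,l\asymp K$ and $m\notin\mathbb Zm_*$. By Lemma 3.1, $|m|\ge4$, and the distances of $k$ and $l$ from all the $K_i$ tend to infinity. By the convexity of $d_k$, each $m$ belongs to at most two exceptional triples. From (4.6),
$$D_{mkl}+\mu_k+\mu_l-m\cdot\mu=D_{mkl}-\varepsilon^2K\big(\Lambda_m(I)+o(1)\big).$$

Pass to a subsequence along which the exceptional $m$ are fixed and each $D_{mkl}/(\varepsilon^2K)$ has a finite or infinite limit. None of these $\Lambda_m$ is constant on the hyperplane $\Lambda_{m_*}(I)=\Lambda_{m_*}(I^0)$. Choose $I^1$ on this hyperplane, close to $I^0$, so that each $\Lambda_m(I^1)$ differs from the corresponding limit. Then, whenever $I\to I^1$,
$$|D_{mkl}+\mu_k+\mu_l-m\cdot\mu|\gtrsim\varepsilon^2K\quad\text{for all exceptional triples.}\tag{4.9}$$

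Let $\chi_*$ minimize $\partial_\chi V_0(x^0,I^1,\cdot)$. Since $V=o(\varepsilon^2K)$, the intermediate value theorem and (4.7) give $I\to I^1$ with $\Delta+V(\chi_*)=0$. Put $\lambda=-V'(\chi_*)$. By (4.8), and because $V_0$ is even,
$$\lambda\asymp K^{-e_0},\qquad\Delta+V(\chi_*)=0,\qquad|V'|\le(1+o(1))\lambda,\qquad|V''|\le C\lambda .\tag{4.10}$$

Finally set $\varphi=\Omega t$. Write $\bar z$ for the truncated series and $\bar\alpha,\bar\beta$ for its angles, and put $c_1=\cos\bar\alpha$, $c_2=\cos\bar\beta$. On the two halves of the circle we get functions $\chi_\pm,\Theta_\pm$ of $(t,r)$, and operators
$$\bar D_+=\partial_t+c_1\partial_r,\qquad \bar D_-=\partial_t-c_2\partial_r .$$
They have the following properties, uniformly in $t$.

- The functions $\bar z$, $\Theta_\pm$ and $\chi_\pm-m_*\cdot\Omega t\pm J\rho(r-a)$ are $O(1/K)$ in $C^{s+4}$.
- The equations $\mathcal M(\bar z)=0$, (4.3) and (4.4) hold up to $O(\lambda^M)$ in $C^{s+3}$.
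- At $r=a$ and $r=1$ we have $\bar z=0$, $\Theta_+=\Theta_-$, $\chi_+\equiv\chi_-$ mod $2\pi$, and $\partial_r\chi_+=-\partial_r\chi_-$. The last identity holds because $c$ is continuous, so that $Y$ is $C^1$.

From (2.2), both $\partial_rc_1$ and $-\partial_rc_2$ have the form $\bar D_\pm\log(c_1+c_2)-\kappa+O(\lambda^M)$, with the respective sign. Differentiating (4.3) in $r$, we find that the weights
$$W_\pm=\frac{2J\rho}{(c_1+c_2)|\partial_r\chi_\pm|}=1+o(1)$$
agree on the boundary and satisfy
$$\bar D_\pm\log W_\pm+\kappa=-V'(\chi_\pm)+O(\lambda^M).\tag{4.11}$$

## 5. The linearized equation

Let $a^{\mu\nu}$ be the symmetric matrix $\partial\Pi^\mu/\partial z_\nu$, evaluated at $\bar z$. We consider $C^1$ solutions of
$$\partial_\mu(ra^{\mu\nu}\partial_\nu u)=0,\qquad u|_{r=a,1}=0,\tag{5.1}$$
and write $\|u\|_E=\|\partial u\|_{L^2}$. The energy may grow exponentially. The next lemma shows that the $L^2$ norm stays much smaller than the energy norm when it does.

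**Lemma 5.1.** *If $|t-t_1|\le\lambda^{-2}$, then*
$$\|u(t)\|_{L^2}\le\lambda^{-5}\|u(t_1)\|_E+\lambda^2\sup\|u\|_E ,$$
*where the supremum is over the times between $t$ and $t_1$.*

**Proof.** In this proof, exponents written as $K^C$ are absolute. Let $e_k$ be the orthonormal eigenfunctions. Let $u_k$ and $\pi_k$ be the coefficients of $u$ and of the momentum $\pi=a^{0\nu}\partial_\nu u$, and put
$$U_k=(\omega_k^{1/2}u_k-i\omega_k^{-1/2}\pi_k)/\sqrt2 .$$
Equation (5.1) has the Hamiltonian
$$\tfrac12\int\big[(\pi-a^{01}u_r)^2/a^{00}-a^{11}u_r^2\big]\,r\,dr.$$

*Step 1: the excited modes.* The functions
$$A_q^{-1}\partial_{\varphi_q}\bar z,\qquad\partial_{A_q}\bar z+(t-t_1)\,\partial_{A_q}\Omega\cdot\partial_\varphi\bar z$$
solve (5.1) up to $O(\lambda^{M-3})$. So their symplectic products with $u$ are almost conserved.

Let $S_q$ be the symplectic product of $(u,\pi)$ with the derivative of $(\bar z,\Pi^0(\partial\bar z))$ with respect to $A_qe^{-i\varphi_q}$, normalized so that $S_q=U_{k_q}$ at $A=0$. It follows that
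$$|S_q(t)|\le C\lambda^{-2}\|u(t_1)\|_E+\lambda^{M-8}\sup\|u\|_E.\tag{5.2}$$

Add $K^{-6}\sum|S_q|^2$ to the Hamiltonian, and compensate by a forcing term. Then
$$\dot U=i(PU+Q\bar U)+O_{\ell^2}(|S|),\qquad P=P^*,\quad Q=Q^T.$$
Here $P=\operatorname{diag}(\tilde\omega_k)+P'$, where $\tilde\omega_k=\omega_k+K^{-6}$ for the excited modes and $\tilde\omega_k=\omega_k$ for the others. We expand $P'$ and $Q$ to degree $N$ in $A$. The remainder is a form of size $O(\lambda^M)\|u\|_E^2$.

*Step 2: matrix bounds.* For $Q=\sum Q_me^{im\cdot\varphi}$, put
$$\|Q\|=\sum_mK^{|m|}\sup_{k,l}\frac{(1+|k-l|)^2}{\sqrt{kl}}|Q_{mkl}|,\qquad\|Z\|_1=\big\|\big((k+l)Z_{kl}\big)\big\|.$$
We claim that $\|P'\|+\|Q\|\le\varepsilon^2K^C$, and that the terms of degree at least four have norm at most $\varepsilon^4K^C$.

Let $f$ be $\sqrt r\,e_k$ or $\sqrt r\,e_k'/\omega_k$, and let $g$ be one of the same two functions with index $l$. For a smooth coefficient $b$, Green's formula gives
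$$(\omega_l^2-\omega_k^2)\int bfg=\big[b(f'g-fg')\big]_a^1-\int b'(f'g-fg')+O(\|b\|_\infty).$$
The boundary term is $O(\|b\|_\infty)$. For the mixed products this uses the fact that $a^{01}=0$ on the boundary. Applying the same formula to the integrals on the right, we get
$$\Big|\int bfg\Big|\le C\|b\|_{C^2}(1+|k-l|)^{-2}.$$
The coefficient of $U_l$ or $\bar U_l$ in $S_q-U_{k_q}$ is $O(\varepsilon^2K^Cl^{-3/2})$, by integration by parts. The claim now follows from Lemma 4.1.

Direct summation also shows that $\|QZ\|+\|ZQ\|\le C\|Q\|\|Z\|_1$.

*Step 3: removing $Q$.* We solve the Riccati equation
$$(\tilde\omega_k+\tilde\omega_l-m\cdot\Omega)Z_{mkl}=(Q-P'Z-Z\bar P'+Z\bar QZ)_{mkl}\tag{5.3}$$
for a symmetric $Z$ whose harmonics have $|m|\le N$ even. For a triple that is not exceptional, the factor on the left has modulus at least $K^{-C}(k+l)$. For the trivial triples this is due to the added term $K^{-6}$.

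By Lemma 3.1(c), the quadratic part of $Q$ vanishes on exceptional triples, and the quadratic part of $P'$ does not couple two different exceptional triples. Its diagonal contribution is $\mu_k+\mu_l$. We move this to the left side and use (4.9).

Now divide by the factors on the left. Use the norm $\|\cdot\|_1$ on the ordinary entries, plus $\varepsilon\|\cdot\|_1$ on the exceptional ones. The source term has norm at most $\varepsilon^2K^C$, and the linear part has operator norm at most $\varepsilon K^C$. On the ball of radius $\varepsilon^{3/2}$, the quadratic part has Lipschitz constant at most $\varepsilon^{1/2}K^C$. The contraction principle gives a solution with $\|Z\|_1=o(1)$. The omitted harmonics are $O(K^{-N})$.

*Step 4: the wave action.* Put
$$\hat U=U+Z\bar U,\qquad \hat P=P-Z\bar Q,\qquad \mathcal G=1-Z\bar Z.$$
Up to the forcing and the truncation errors, (5.3) gives
$$\dot{\hat U}=i\hat P\hat U,\qquad\dot{\mathcal G}=i\hat P\mathcal G-i\mathcal G\hat P^*.$$
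By Schur's test, $Z$ has norm $o(1)$ on $\ell^2$, and also on $\ell^2$ with the weights $k^{\pm1/2}$. Therefore $\mathcal N=(\mathcal G^{-1}\hat U,\hat U)$ is comparable to $\|U\|_{\ell^2}^2$, and
$$|\dot{\mathcal N}|\le C|S|\,\mathcal N^{1/2}+C\lambda^M\|u\|_E^2 .$$
Since $\|u\|_{L^2}\lesssim\mathcal N^{1/2}\lesssim\|u\|_E$, the lemma follows from (5.2). ∎

## 6. Evolution of the energy

Consider a membrane with radial data tending to zero. It need not remain a graph. By (2.4), we can evaluate the functions of Section 4 at $(t,r(t,\sigma))$. Put
$$w=z-\bar z,\qquad\xi=\alpha-\bar\alpha,\qquad\zeta=\beta-\bar\beta,$$
$$s_1=\sin\xi,\qquad s_2=\sin\zeta,\qquad F_1=1-\cos\xi,\qquad F_2=1-\cos\zeta,$$
$$\mathcal E=\lambda^M+\int_0^E(F_1+F_2)\,d\sigma .$$
At both ends $w=0$ and $\xi=\zeta$.

Let $\Sigma=c_1s_1+c_2s_2-F_1\sin\bar\alpha-F_2\sin\bar\beta$. From (2.2),
$$\begin{aligned}
D_-\xi&=\Sigma/(2r)-\bar\alpha_r(s_2\sin\bar\beta+c_2F_2)+O(\lambda^M),\\
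D_+\zeta&=-\Sigma/(2r)+\bar\beta_r(s_1\sin\bar\alpha+c_1F_1)+O(\lambda^M),\\
2rr_\sigma&=c_1+c_2-s_1\sin\bar\alpha-s_2\sin\bar\beta-c_1F_1-c_2F_2,\\
D_+w&=(c_1+\bar z_r\sin\bar\alpha)s_1+O(F_1),\\
D_-w&=-(c_2+\bar z_r\sin\bar\beta)s_2+O(F_2).
\end{aligned}\tag{6.1}$$
In particular, $\|w\|_{H^1}\le C\mathcal E^{1/2}$.

A *ray* follows $D_+$ and $D_-$ alternately, switching at the ends. By (2.4), each leg takes time $L+o(1)$. Along a ray, let $F_*=F_1$ on the legs of $D_+$, and $F_*=F_2$ on the legs of $D_-$.

**Lemma 6.1.** *Along any ray, $\int_t^{t+1}F_*\le C\mathcal E(t)$. As long as $\mathcal E\le\lambda^4$,*
$$\mathcal E(t)\le2\mathcal E(0)+\int_0^t\big(\tfrac98\lambda\mathcal E+C\lambda^{-1}\|w\|_{L^2}^2\big)\,dt'.\tag{6.2}$$

**Proof.** Write $\operatorname{div}_\pm F=\partial_tF\pm\partial_\sigma(rF)$, and let
$$\mathcal R=F_1\sqrt{F_2}+F_2\sqrt{F_1}+\lambda^M\sqrt{F_1+F_2}.$$
We use (6.1) and the identity $s_i^2+F_i^2=2F_i$. All higher order terms that involve only one family cancel, and
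$$\operatorname{div}_-F_1=\kappa F_1+b_1s_1s_2+O(\mathcal R),\qquad\operatorname{div}_+F_2=\kappa F_2-b_2s_1s_2+O(\mathcal R).\tag{6.3}$$
Here $b_1=c_2/(2r)-\bar\alpha_r\sin\bar\beta$ and $b_2=c_1/(2r)-\bar\beta_r\sin\bar\alpha$. In particular, $|\dot{\mathcal E}|\le C\mathcal E$.

The function
$$\Phi=\int_0^\sigma(F_1+F_2)-\frac\sigma E\int_0^E(F_1+F_2)$$
vanishes at both ends, and
$$D_+\Phi=2rF_1+O(\mathcal E),\qquad D_-\Phi=-2rF_2+O(\mathcal E).$$
This proves the bound along rays. It also gives
$$4\int rF_1F_2=\frac d{dt}\int\Phi(F_2-F_1)+O(\mathcal E^2).$$
Now $F_1\sqrt{F_2}\le\lambda^2F_1+\lambda^{-2}F_1F_2$, and likewise with the indices exchanged. If $\mathcal E\le\lambda^4$, we conclude that $\int\mathcal R$ is at most $C\lambda^2\mathcal E$ plus the time derivative of a quantity $O(\lambda^2\mathcal E)$.

By (6.3), (4.10) and (4.11),
$$\frac d{dt}\int(W_-F_1+W_+F_2)\le(1+o(1))\lambda\mathcal E+\int bs_1s_2+C\int\mathcal R,$$
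where $b=W_-b_1-W_+b_2$ is $o(1)$ in $C^1$. Finally, (6.1) gives
$$\operatorname{div}_-\frac{b\,w\,s_1}{c_2+\bar z_r\sin\bar\beta}=-bs_1s_2+O\Big(\mathcal R+|w|\big(\sqrt{F_1+F_2}+\lambda^M\big)\Big).$$
Integrate this identity, add it to the previous inequality, and apply Young's inequality to $\|w\|_{L^2}\mathcal E^{1/2}$. This gives (6.2). ∎

**Lemma 6.2.** *For $|t-t_1|\le\lambda^{-2}$, solutions of* (5.1) *satisfy*
$$\|u(t)\|_E\le C\lambda^{-7}e^{\frac58\lambda|t-t_1|}\|u(t_1)\|_E,\qquad\|\partial u(t)\|_\infty\le C\lambda^{-8}e^{\frac98\lambda|t-t_1|}\|\partial u(t_1)\|_\infty .$$

**Proof.** Let $\xi,\zeta$ now be the first variations of the angles in the direction $u$. They satisfy the linearization of (6.1) along $\bar D_\pm$, with errors $O(\lambda^M|\partial u|)$.

The proof of Lemma 6.1 therefore applies on the graph of $\bar z$, with
$$w=u,\qquad (s_1,s_2)=(\xi,\zeta),\qquad F_i=s_i^2/2,\qquad d\sigma=2r\,dr/(c_1+c_2).$$
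There are no cubic terms, and $\mathcal R$ is replaced by $\lambda^M(F_1+F_2)$. The proof applies in both time directions, because (4.10) bounds $|V'|$. Inserting Lemma 5.1 into (6.2) and using Gronwall's inequality gives the first estimate.

Along the rays of $\bar z$,
$$\bar D_-(\sqrt r\,\xi)=\kappa\sqrt r\,\xi+O(|\zeta|+\lambda^M|\xi|),$$
and the same holds for $\bar D_+$ with $\xi$ and $\zeta$ exchanged. By (4.11), $|\int_t^{t'}\kappa|\le1+\frac98\lambda|t-t'|$. Duhamel's formula, the bound along rays and the first estimate give the second estimate. ∎

**Lemma 6.3.** *Let $\mathcal B(t)=\lambda^{-20}\mathcal E(0)e^{\frac32\lambda t}$. Then $\mathcal E(t)\le\mathcal B(t)$ as long as the membrane exists, $t\le\lambda^{-2}$, and $\mathcal B(t)\le\lambda^{24}$.*

**Proof.** Assume that the bound holds on $[0,t_1]$. We estimate $w(t_1)$ by duality.

Given a solution $u$ of (5.1), define $\tilde u$ by
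$$d\tilde u=r\big(a^{0\nu}\partial_\nu u\,dr-a^{1\nu}\partial_\nu u\,dt\big).$$
Extend $u$ and $\tilde u$ outside $[a,1]$ as constants in $r$. We have $rr_\sigma\ge\frac12$ outside a set of measure $O(\mathcal E)$. So the set of $\sigma$ for which $r\notin(a,1)$ also has measure $O(\mathcal E)$.

By (2.1), the form $\varpi=z_t\,d\sigma+r^2z_\sigma\,dt$ is closed. On a graph it equals $r(\Pi^0dr-\Pi^1dt)$. Let $\bar\varpi$ be this last form for $\bar z$, so that $d\bar\varpi=O(\lambda^M)$. The form
$$\Xi=u(\varpi-\bar\varpi)-w\,d\tilde u$$
vanishes at both ends, and
$$d\Xi=du\wedge(\varpi-\bar\varpi)-dw\wedge d\tilde u-u\,d\bar\varpi .$$

By (2.2), the coefficient of $dt\wedge d\sigma$ in the first two terms is a trigonometric polynomial in $(\alpha,\beta)$, with coefficients $O(\|\partial u\|_\infty)$. For $a<r<1$ and $(\alpha,\beta)$ near $(\bar\alpha,\bar\beta)$, it equals
$$rr_\sigma\,\partial_\mu u\,\big[\Pi^\mu(\partial z)-\Pi^\mu(\partial\bar z)-a^{\mu\nu}\partial_\nu(z-\bar z)\big],$$
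which vanishes to second order. It is therefore $O(\|\partial u\|_\infty(F_1+F_2))$ for all values of the angles. By Stokes' theorem,
$$\Big|\frac d{dt}\int_{\{t\}\times[0,E]}\Xi\Big|\le C\|\partial u\|_\infty\,\mathcal E.\tag{6.4}$$

The lower bound on $rr_\sigma$ gives an increasing bi-Lipschitz map $\hat\sigma:[a,1]\to[0,E]$, extended by constants, with $\hat\sigma(r(t_1,\sigma))=\sigma+O(\mathcal E)$. At time $t_1$, prescribe $u=0$ and momentum $w(t_1,\hat\sigma(r))$. This momentum is continuous and vanishes at the ends, so the method of characteristics gives a $C^1$ solution. It satisfies
$$\|\partial u(t_1)\|_\infty\le C\mathcal E^{1/2},\qquad-\int_{\{t_1\}\times[0,E]}\Xi\ge\tfrac12\|w\|_{L^2}^2-C\mathcal E^{3/2}.$$

At time $0$ we have $|\int\Xi|\le C\|u(0)\|_E\,\mathcal E(0)^{1/2}$. By (6.4) and Lemma 6.2, with $\mathcal B=\mathcal B(t_1)$,
$$\|w(t_1)\|_{L^2}^2\le C\mathcal B^{1/2}\Big(\lambda^{-7}e^{\frac58\lambda t_1}\mathcal E(0)^{1/2}+\lambda^{-9}\mathcal B\Big)\le C\lambda^3\mathcal B .$$
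The same bound holds at all earlier times. Now (6.2) gives $\mathcal E(t_1)\le(\frac34+o(1))\mathcal B(t_1)$, and the lemma follows by continuity. ∎

## 7. Nonlinear instability

**Proof of Theorem 2.1.**

*The data.* Solve $\mathcal M(z)=0$ with $r$ as the evolution variable, using the Cauchy data of $\bar z$ on $r=a$ and on $r=1$. This gives exact smooth solutions in fixed neighbourhoods of $(0,a)$ and $(0,1)$. They vanish on the boundary and differ from $\bar z$ by $O(\lambda^M)$ in $C^{s+1}$. Glue their initial values to those of $\bar z$ with fixed cutoffs.

Since $J\ge9$, there is $r_*\in[\frac{1+a}2,\frac{3+a}4]$ with $\chi_-(0,r_*)\equiv\chi_*$ mod $2\pi$. Fix $f\in C_c^\infty(-2,2)$ with $f(\pm1)=\pm1$. Add to the initial velocity the pulse
$$\delta\,f\big((r-r_*)/\lambda^{24}\big),\qquad\delta=\lambda^{24s+1}.$$

The resulting data are smooth and are $O(1/K)$ in $C^s$. They generate a membrane for a short time, because near the boundary they are the data of exact solutions. Since $\lambda^M=\delta^2\lambda^{24}$, they also satisfy
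$$\mathcal E(0)\le C\delta^2\lambda^{24}.$$

Define $T$ by $e^{\lambda T}=4/\delta$, and suppose that the membrane exists on $[0,T+2]$. On this interval $\mathcal B\le C\lambda^4\delta^{1/2}\le\lambda^{24}$. Lemmas 6.1 and 6.3 give, along any ray,
$$\int_t^{t+1}\big(\sqrt{F_*}+\lambda^M\big)\le C\delta\lambda^2e^{\frac34\lambda t}\le\lambda^{12}.\tag{7.1}$$

*Phase locking.* Consider the two rays that start along $D_-$ at the points $r_*\pm\lambda^{24}$. Along each of them, $\chi$ is continuous modulo $2\pi$, and
$$\dot\chi=\Delta+V(\chi)+O(\sqrt{F_*}+\lambda^M).$$
By (4.10), $\chi_*$ is an attracting zero of $\Delta+V$, with rate $\lambda$. So (7.1) gives $\chi=\chi_*+O(\lambda^{11})$. By (4.11),
$$\int_0^t\kappa=\lambda t+o(1)\qquad(0\le t\le T+2).\tag{7.2}$$

*Amplification.* Along either ray, let $\varsigma=\xi$ on the legs of $D_-$, and $\varsigma=\zeta$ on the legs of $D_+$. This angle is continuous, and $\varsigma(0)=\pm\delta(1+o(1))$. Put
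$$v=r^{-1/2}\cot(\varsigma/2)-\Theta .$$

On a leg of $D_-$ we have $\dot r=-c_2+O(\sqrt{F_2})$. By (6.1),
$$\frac d{dt}\cot\frac\xi2=-\frac{\dot\xi}{F_1}=-\frac{c_1}{2r}\cot\frac\xi2+\frac{\sin\bar\alpha}{2r}+O\Big(\frac{\sqrt{F_2}+\lambda^M}{F_1}\Big).$$
On a leg of $D_+$ we have $\dot r=c_1+O(\sqrt{F_1})$, and the main terms are $\frac{c_2}{2r}\cot\frac\zeta2-\frac{\sin\bar\beta}{2r}$. In both cases (4.4) gives
$$\dot v=-\kappa v+O\big((1+v^2)(\sqrt{F_*}+\lambda^M)\big).$$

Suppose that $|v|$ stays within a factor $2$ of $|v(0)|e^{-\lambda t}$. Then $|v|$ is bounded below. By (7.1), the total error in $\log|v|$ is at most
$$C\int_0^\infty\delta^{-1}e^{-\lambda t}\,\delta\lambda^2e^{\frac34\lambda t}\,dt=O(\lambda).$$
By (7.2) and continuity, it follows that
$$v(t)=\pm\frac{2+o(1)}{\delta\sqrt{r_*}}\,e^{-\lambda t}\qquad(0\le t\le T+2).$$

Since $r_*>\frac12$ and $r\le1+o(1)$, we obtain $0<\pm\cot(\varsigma/2)<\frac34$ on $[T,T+2]$. So there is a fixed $c_*>0$ such that, on this interval,
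$$\varsigma>\tfrac\pi2+c_*\ \text{ on the first ray},\qquad\varsigma<-\tfrac\pi2-c_*\ \text{ on the second ray}.$$

*The singularity.* During $[T,T+2]$ the first ray crosses the whole interval $[0,E]$, so it meets the second ray. The two values of $\varsigma$ differ there. Hence the meeting point is interior, and the rays belong to opposite families. At that point
$$|\alpha-\beta|\ge|\xi-\zeta|-o(1)>\pi ,$$
which contradicts (2.3).

Thus no membrane with these data exists on $[0,T+2]$. Since $T+2\le K^{e_0+1}$ and $\eta=O(1/K)$, the theorem follows. ∎
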